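\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{hyp}{Assumption}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{proposition}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{remark}[teo]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Rad{\mathcal{R}}
\def\A{\mathcal{A}}
\def\bj{\mathbf{j}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}

\title{Asymptotic rigidity of a bound system of radiating charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider any number of rigid classical charges coupled to the Maxwell
field, possibly in static external fields. The charges may have any sign and
size, and the initial datum is only required to have finite energy. We show
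that, unless the system breaks up, all accelerations and relative velocities
tend to zero, and that bounded orbits approach the set of stationary states.
The Wiener condition on the form factor, which appears in the known results
for a single charge, is replaced by the requirement that the zeros of its
Fourier transform contain no infinite arithmetic progression. This requirement
cannot be dropped. The argument combines an invariance principle of LaSalle
type with the use of retarded multipole moments as coordinates. Its main step
is a kinematic theorem: no charged part of a bound system can accelerate
unless the system radiates.
\end{abstract}

\section{Introduction}

The subject of this paper is the long time behaviour of finitely many
classical charges moving in the electromagnetic field that they produce. We
ask whether a bound system of charges can keep its internal motion for ever,
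or whether the emission of radiation must bring it to an end.

The question is as old as the planetary model of the atom, and the expected
answer is not always right: Schott \cite{schott} found periodic orbits on
which a charged spherical shell does not radiate (see also \cite{BW,goedecke}).
The rigorous theory began with the work of Komech, Spohn and Kunze \cite{KSK}
on the scalar field and of Komech and Spohn \cite{KS} on the Maxwell field.
These papers treat one particle and initial fields with a prescribed decay.
They assume the \emph{Wiener condition}, namely that the Fourier transform of
the charge distribution has no zeros, and they show that the acceleration
tends to zero and that bounded orbits approach stationary states. Convergence
of the velocity of a free charge was proved in \cite{IKM}. The Wiener condition
can be traded for smallness of the charge \cite{IKS,germain}, and the data in
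\cite{germain} are only of finite energy. For several charges the dynamics is
known to be global \cite{BDD}, and effective equations have been derived on
long but finite time intervals \cite{KuS}. Accounts of the subject are given in
\cite{spohn,KK}. We know of no result on relaxation as $t\to\infty$ that covers
a bound system of two or more charges, or one large charge without the Wiener
condition.

Our aim is to settle both cases. We use the Abraham model, as in \cite{KS}: the
particles have relativistic kinetic energy, and their charges are spread
according to a common rigid radial form factor. Static external fields are
allowed, provided they exert no net force on a neutral group of coinciding
particles.

We prove the following alternative for every solution of finite energy
(Theorem \ref{main}). Either the distance between two of the particles is
unbounded, or all accelerations and relative velocities tend to zero and the
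field near the particles approaches the sum of their comoving Coulomb fields.
If the orbits are bounded, as happens in a trap, the solution approaches the
set of stationary states. The Fourier transform of the form factor may have
infinitely many zeros, as long as they contain no infinite arithmetic
progression. Schott's orbits show that some condition of this kind is needed.
Under the Wiener condition, and for almost all values of the charges, we also
prove that the accelerations tend to zero along every solution, whether it
breaks up or not (Theorem \ref{main2}).

We obtain no rate of convergence, and we do not prove that the common velocity
of a free cluster has a limit. For equal charges we say nothing about the
solutions that break up; Remark \ref{hyperbola} shows an obstacle.

The plan of the proof comes from the work of Bambusi and Haus on tidal friction
\cite{BH} (see also \cite{HB}). They observe that an external gravitational
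field sees a satellite through its moments of inertia, and they take these
moments as coordinates. LaSalle's principle \cite{lasalle} then reduces the
problem to the motions that dissipate no energy, and these are shown to be
rigid. Here radiation plays the part of friction. It sees the charges through
their moments on null planes, which we take as coordinates in Section
\ref{s.coord}. In Section \ref{s.kin} we classify the motions that do not
radiate. Section \ref{s.cons} contains the equations and their elementary
properties, and Section \ref{s.diss} the invariance principle and the main
results.

Two difficulties have to be overcome. The first is interference. The radiation
of one charge determines its acceleration, whereas for several charges one
only controls a sum of contributions emitted at different times, and any given
number of multipoles can be made to cancel. We handle this by a recursion among
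the moments, of the kind used for the converse of Abel's theorem \cite{wood},
and by unique continuation. The second difficulty is that the zeros of the form
factor make some frequencies invisible. We replace the smearing of the charges
in space by a smearing in time, which gives the same radiation but leaves the
sources on curves. A motion that does not radiate then produces a weighted
tiling of the time axis, to which we apply the method of Kolountzakis and
Lagarias \cite{KL}.

\section{Coordinates on null planes}
\label{s.coord}

In this section and in the next one the motion of the particles is prescribed,
and no equation of motion is used.

\subsection{General considerations}

The speed of light is one. The particles carry nonzero charges
$e_1,\dots,e_N$. The form factor $\varphi\in C_c^\infty(\R^3)$ is real, radial,
supported in $\{|x|\le a\}$, and has integral one. Its projection
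$$
\varphi_1(s):=\int_{\R^2}\varphi(s,y)\,dy
$$
is even and supported in $[-a,a]$, and $\hat\varphi_1(|k|)=\hat\varphi(k)$. Put
$$
Z:=\{\lambda\in\R:\hat\varphi_1(\lambda)=0\}\ .
$$
The function $\hat\varphi_1$ is entire of exponential type and
$\hat\varphi_1(0)=1$. So $Z$ is discrete, and Jensen's formula gives
\begin{equation}\label{count}
\#\big(Z\cap[-L,L]\big)\le CL\ .
\end{equation}

\begin{hyp}\label{h.AP}
The set $Z$ contains no infinite arithmetic progression.
\end{hyp}

\begin{remark}\label{r.examples}
The Wiener condition is $Z=\emptyset$; such form factors exist \cite{KSK}.
Convolving one of them with the density of a homogeneous unit ball gives
$Z=\{\lambda\ne0:\tan\lambda=\lambda\}$. On this set $\cos\lambda$ is nonzero
and tends to zero at infinity, which cannot happen along an arithmetic
progression. Thus Assumption \ref{h.AP} holds although the Wiener condition
fails. Convolving instead with the uniform measure on a sphere of radius
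$\pi/\Omega$ gives $Z=\Omega\Z\setminus\{0\}$, which is Schott's case.
\end{remark}

\begin{defi}
A \textbf{motion} is a family of curves $q_j\in C^2(\R,\R^3)$ with
$|\dot q_j|\le\bar v<1$ and $\ddot q_j$ bounded. It is \textbf{bound} if all the
distances $|q_i-q_j|$ are bounded. A \textbf{group} at time $t$ is a maximal set
of particles occupying the same point. A set of particles is \textbf{neutral}
if its total charge is zero, and \textbf{charged} otherwise. A time is
\textbf{regular} if the partition into groups is constant near it.
\end{defi}

The regular times form an open dense set, since the boundary of each closed
set $\{t:q_i(t)=q_j(t)\}$ is nowhere dense.

For $s\in\R$ and $\omega\in S^2$, the world line of the $j$-th particle meets
the null plane $\{t-\omega\cdot x=s\}$ at exactly one time
$\tau_j(s,\omega)$. Define the retarded dipole moment and the radiation
amplitude by
\begin{equation}\label{rad}
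D(s,\omega):=\sum_je_j\,q_j\big(\tau_j(s,\omega)\big)\ ,\qquad
\Rad:=\varphi_1*\partial_s^2D_\perp\ .
\end{equation}
Here $\perp$ denotes the component orthogonal to $\omega$, and the convolution
acts on $s$.

\begin{defi}
A motion is \textbf{non-radiating} if $\Rad\equiv0$.
\end{defi}

\subsection{Transverse moments as adapted coordinates}

Fix $\omega$ and identify $\omega^\perp$ with $\C$. Let $w_j(s)\in\C$ be the
orthogonal projection of $q_j(\tau_j(s,\omega))$ on $\omega^\perp$. The
functions $w_j$ are $C^2$ and Lipschitz, and in a bound motion their
differences are bounded. The \emph{transverse moments} are
\begin{equation}\label{moments}
\mu_k(s):=\sum_je_j\,w_j(s)^k\ ,\qquad k=0,1,2,\dots
\end{equation}

\begin{remark}\label{r.vander}
By Vandermonde's determinant, a measure on $\C$ with at most $n$ atoms vanishes
if its moments of order less than $n$ do. So $\mu_0,\dots,\mu_{2N-1}$ determine
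the measure $\sum_je_j\delta_{w_j}$, and can serve as coordinates for it.
\end{remark}

The amplitude $\Rad$ involves only $\mu_1$. However, its vanishing in all
directions constrains every moment.

\begin{teo}\label{t.moments}
In a non-radiating motion, $\varphi_1*\mu_k$ is a polynomial of degree at most
$k$, for every $\omega$ and $k$. In particular
$\supp\hat\mu_k\subset Z\cup\{0\}$.
\end{teo}

\begin{proof}
By rotation we may take $\omega=(0,0,1)$. For $\zeta\in\C$ put
$$
\omega_\zeta:=\frac{(2\operatorname{Re}\zeta,\ 2\operatorname{Im}\zeta,\ 1-|\zeta|^2)}{1+|\zeta|^2}\ .
$$
Writing $w=x_1+ix_2$, consider the linear forms on space-time
\begin{align*}
\Theta_\zeta&:=(1+|\zeta|^2)(t-\omega_\zeta\cdot x)
=t-x_3+|\zeta|^2(t+x_3)-\zeta\bar w-\bar\zeta w\ ,\\
\eta_\zeta&:=\partial_{\bar\zeta}\Theta_\zeta=\zeta(t+x_3)-w\ .
\end{align*}
Let $X=X_{j,r}(s,\zeta)$ be the point where the $j$-th world line, shifted in
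time by $r$, meets the plane $\{\Theta_\zeta=s\}$. Since $X$ moves along a fixed
curve, differentiation of $\Theta_\zeta(X)=s$ gives
$\partial_{\bar\zeta}X=-\eta_\zeta(X)\,\partial_sX$. Moreover $\eta_\zeta$ is
holomorphic in $\zeta$. Therefore the functions
$$
M_k(s,\zeta):=\sum_je_j\int\varphi_1(r)\,\eta_\zeta\big(X_{j,r}(s,\zeta)\big)^k\,dr
$$
satisfy
\begin{equation}\label{recursion}
k\,\partial_sM_{k+1}=-(k+1)\,\partial_{\bar\zeta}M_k\ .
\end{equation}

The form $\eta_\zeta$ vanishes on $(1,\omega_\zeta)$. So it is the sum of a
multiple of $\Theta_\zeta$ and a form $c\cdot x$, with $c\in\C^3$ and
$c\cdot\omega_\zeta=0$. Hence $M_1$ differs from
$c\cdot(\varphi_1*D)\big(s/(1+|\zeta|^2),\omega_\zeta\big)$ by a linear
function of $s$, and $\Rad\equiv0$ gives $\partial_s^2M_1=0$. By
\eqref{recursion} and induction, $\partial_s^{k+1}M_k=0$ in the sense of
distributions on $\R\times\C$. As $M_k$ is continuous, it is a polynomial in $s$
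of degree at most $k$ for each $\zeta$. Finally
$M_k(\cdot,0)=(-1)^k\varphi_1*\mu_k$.
\end{proof}

\section{Kinematics}
\label{s.kin}

The main result of this section is the following.

\begin{teo}\label{t.rigid}
Let Assumption \ref{h.AP} hold. In a bound non-radiating motion, every charged
group has zero acceleration at every regular time.
\end{teo}

In Subsections \ref{ss.drift}--\ref{ss.tiling} we fix such a motion. We suppose
that it has a charged group at some time, since otherwise there is nothing to
prove.

\subsection{Uniform drift}
\label{ss.drift}

The first lemma holds for an arbitrary motion.

\begin{lemma}\label{l.three}
Fix $j$. Suppose that for three distinct directions $\omega$ there is
$c_\omega\in\C$ such that $w_j(s)-c_\omega s$ is bounded (resp.\ constant).
Then $q_j(t)-vt$ is bounded (resp.\ constant) for some $v$ with $|v|\le\bar v$.
\end{lemma}

\begin{proof}
The kernel of the linear map
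$(t,x)\mapsto x_\perp-c_\omega(t-\omega\cdot x)$ is a two-dimensional plane
containing $(1,\omega)$. No such plane contains three null directions, so the
three kernels intersect in a space of dimension at most one. The world line
stays at bounded distance from this space (resp.\ in a translate of it). The
space is therefore spanned by a vector $(1,v)$ with $|v|\le\bar v$.
\end{proof}

\begin{lemma}\label{l.drift}
There is $v$, with $|v|\le\bar v$, such that $q_j(t)-vt$ is bounded for all $j$.
\end{lemma}

\begin{proof}
Take a point of space-time occupied by a charged group. A world line that does
not pass through this point meets its light cone twice. So, for all but
finitely many $\omega$, the null line through the point in the direction
$(1,\omega)$ meets only the particles of the group. For such an $\omega$ the
measure $\sum_je_j\delta_{w_j(s)}$ is nonzero for some $s$. By Remark
\ref{r.vander} there is a smallest $m\ge0$ with $\mu_m\not\equiv0$. Since the
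lower moments vanish,
\begin{equation}\label{centred}
\mu_m=\sum_je_j(w_j-w_1)^m\ ,\quad
\mu_{m+1}-(m+1)w_1\mu_m=\sum_je_j(w_j-w_1)^{m+1}\ ,
\end{equation}
and both expressions are bounded.

Choose $\lambda\in\supp\hat\mu_m$. Let $K$ be a Schwartz function such that
$\hat K=1$ near $\lambda$ and $\supp\hat K$ contains no other point of
$Z\cup\{0\}$. By Theorem \ref{t.moments}, the Fourier transforms of $K*\mu_m$
and $K*\mu_{m+1}$ are supported at $\lambda$. Hence
$$
K*\mu_m=\kappa e^{i\lambda s}\ ,\qquad K*\mu_{m+1}=\pi(s)e^{i\lambda s}\ ,
$$
where $\pi$ is a polynomial and $\kappa$ is a nonzero constant, because $\mu_m$
is bounded. As $w_1$ is Lipschitz, $K*(w_1\mu_m)=w_1\,(K*\mu_m)+O(1)$. Thus
\eqref{centred} gives $(m+1)\kappa\,w_1=\pi+O(1)$, and $\pi$ must be affine.
Lemma \ref{l.three} now applies to $q_1$, and the other particles stay at
bounded distance from $q_1$.
\end{proof}

\subsection{Unique continuation}

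Consider the density and the current of the \emph{point} charges,
$$
\varrho(t):=\sum_je_j\delta_{q_j(t)}\ ,\qquad
J(t):=\sum_je_j\dot q_j(t)\,\delta_{q_j(t)}\ .
$$
We denote convolution in time by $*_t$. With $v$ as in Lemma \ref{l.drift} and
$h\in\R$, we put $u^h(t,x):=u(t+h,x+vh)-u(t,x)$.

\begin{proposition}\label{p.holmgren}
For every $h$ one has $\varphi_1*_tJ^h=0$.
\end{proposition}

We use Holmgren's theorem in the following form \cite[Theorem 8.6.8]{hormander}.

\begin{teo}\label{t.holmgren}
Let $X_1\subset X_2\subset\R^4$ be open and convex, and suppose that every null
hyperplane meeting $X_2$ meets $X_1$. Then a distribution that solves the wave
equation in $X_2$ and vanishes in $X_1$ vanishes in $X_2$.
\end{teo}

\begin{proof}[Proof of Proposition \ref{p.holmgren}]
Put $\tilde J:=\varphi_1*_tJ$ and $\sigma:=\curl\tilde J$, and let $b$ be the
retarded solution of $(\partial_t^2-\Delta)b=\sigma$. Then $b$ is the
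convolution in time of $\varphi_1$ with the Li\'enard--Wiechert magnetic field.
That field is $O(d^{-2}+d^{-1})$ at distance $d$ from the particles, so $b$ is
locally integrable.

\emph{Step 1: $b^h$ vanishes outside a tube.} For $g\in C_c^\infty(\R)$, the
change of variable $s=t-\omega\cdot q_j(t)$ gives
\begin{align*}
\big\langle\sigma,\,g(t-\omega\cdot x)\big\rangle
&=\int\omega\times(\varphi_1*\partial_sD)\,g'(s)\,ds\\
&=-\int\omega\times\Rad\;g(s)\,ds=0\ .
\end{align*}
Hence every space-time mollification of $\sigma$ has zero integral on each null
plane. It is also bounded with all its derivatives and, by Lemma \ref{l.drift},
supported in a tube around the line $x=vt$. We apply Lemma \ref{l.exterior} of
the Appendix to each component and remove the mollification. We find $L_0$ such
that $b^h=0$ for $|x-vt|>L_0$.

\emph{Step 2: $b^h=0$.} Choose $T$ so large that $L:=2L_0+1+|v|T<T$, and fix
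$n>0$. There is a finite union $\Gamma\subset\R^3$ of compact $C^1$ arcs such
that $\tilde J^h(t)$ is supported in $\Gamma$ for all $|t|\le n+T$. So $b^h$
solves the free wave equation for these times and for $x\notin\Gamma$.

Let $|t_0|<n$ and $x_0\notin\Gamma$, with $|x_0-vt_0|\le L_0$. The directions in
which $\Gamma$ is seen from $x_0$ form a null subset of $S^2$, so some ray from
$x_0$ misses $\Gamma$. Let $x_1$ be the point of this ray at distance $L$ from
$x_0$. For small $\delta$, Step 1 shows that $b^h$ vanishes on
$$
X_1:=\{|t-t_0|<T,\ |x-x_1|<\delta\}\ .
$$
Let $X_2$ be the convex hull of $X_1$ and the open ball of radius $\delta$
around $(t_0,x_0)$. If $\delta$ is small, the spatial projection of $X_2$ misses
$\Gamma$. Moreover, since $L<T$, every null hyperplane meeting the ball meets
$X_1$, and by convexity the same holds for $X_2$. By Theorem \ref{t.holmgren},
$b^h$ vanishes near $(t_0,x_0)$. Thus $b^h=0$ almost everywhere, and so $b^h=0$.

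\emph{Step 3.} It follows that $\curl\tilde J^h(t)=0$ for every $t$, by weak
continuity in $t$. Hence the measure $\tilde J^h(t)$ is the gradient of the
locally integrable function $\Delta^{-1}\diver\tilde J^h(t)$. This function is
locally constant outside a finite union of arcs, whose complement is connected
and of full measure. So it is constant, and $\tilde J^h(t)=0$.
\end{proof}

\subsection{Tilings of the time axis}
\label{ss.tiling}

We need two classical theorems. The first combines a theorem of Meyer
\cite{meyer}, based on Cohen's idempotent theorem, with Rosenthal's description
of the discrete sets in the coset ring of $\R$ \cite{rosenthal}. It is used in
this form in \cite{KL}.

\begin{teo}\label{t.meyer}
Let $\Lambda=\sum_{t\in A}c_t\delta_t$ be tempered, where $A\subset\R$ is locally
finite and the $c_t$ take finitely many nonzero values. Suppose that
$\hat\Lambda$ is a Radon measure with $|\hat\Lambda|([-L,L])\le CL$ for large
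$L$. Then each set $\{t\in A:c_t=c\}$ differs by a finite set from a finite
union of progressions $\alpha+T\Z$.
\end{teo}

\begin{teo}[Skolem, Mahler, Lech \cite{lech}]\label{t.SML}
The set of indices $n\ge1$ at which a complex linear recurrence sequence
vanishes is the union of a finite set and finitely many infinite arithmetic
progressions.
\end{teo}

\begin{lemma}\label{l.step}
Let $Q:\R\to\R$ take finitely many values and have a locally finite set of
jumps, and let $n(L)$ be the number of jumps in $[-L,L]$. Suppose that
$\liminf_{L\to\infty}n(L)/L<\infty$ and that $\varphi_1*Q$ is constant. Then $Q$
is constant almost everywhere.
\end{lemma}

\begin{proof}
The function $Q$ is bounded and $\hat Q$ is supported in the discrete set
$Z\cup\{0\}$. Hence
$$
\hat Q=2\pi\sum_{\lambda\in Z\cup\{0\}}a_\lambda\delta_\lambda\ ,\qquad
a_\lambda=\lim_{L\to\infty}\frac1{2L}\int_{-L}^LQ(t)e^{-i\lambda t}dt\ .
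$$
Integration by parts gives $|\lambda a_\lambda|\le C\liminf n(L)/L$. By
\eqref{count}, Theorem \ref{t.meyer} applies to $\Lambda:=Q'$. By inclusion and
exclusion, $\Lambda$ is a finite linear combination of Dirac combs and single
Dirac masses. Collecting the combs with commensurable periods, we write
$$
\Lambda=\Lambda_0+\Lambda_1+\dots+\Lambda_r\ ,
$$
where $\Lambda_0$ has finite support and $\Lambda_1,\dots,\Lambda_r$ are periodic
with pairwise incommensurable periods. The measure $\hat\Lambda_0$ is absolutely
continuous, while $\hat\Lambda$ and the other $\hat\Lambda_i$ are purely atomic.
So $\Lambda_0=0$.

Suppose that $\Lambda\ne0$, say $\Lambda_1\ne0$, with period $T$. The mass of
$\hat\Lambda_1$ at $2\pi n/T$ has the form $c(n)=\sum_lc_lz_l^n$, with finitely
many distinct $z_l$ of modulus one and $c_l\ne0$. By Vandermonde's determinant,
$c(n)\neq0$ for infinitely many $n\ge1$. By Theorem \ref{t.SML}, $c(n)\ne0$ along
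an infinite arithmetic progression. The other $\hat\Lambda_i$ give no mass to
the points $2\pi n/T$, $n\ge1$. Hence $Z$ contains an infinite arithmetic
progression, against Assumption \ref{h.AP}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t.rigid}]
Fix a charged group on an open interval of regular times.

Suppose first that $v\ne0$. For $f\in C_c(\R^3)$, the function
$t\mapsto\langle J^h(t),f\rangle$ has compact support, by Lemma \ref{l.drift}.
By Proposition \ref{p.holmgren} its Fourier transform vanishes outside $Z$, so
the function is zero. Thus $J(t)$ is the translate of $J(0)$ by $vt$. Whenever
the group has nonzero velocity it lies in the finite set $\supp J(0)+vt$, and
therefore its velocity is $v$. A continuous velocity that takes only the values
$0$ and $v$ is constant.

Suppose now that $v=0$. Then the orbits are bounded and $\varphi_1*_tJ$ does not
depend on $t$. Since $\partial_t\varrho=-\diver J$, the measure
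$\varphi_1*_t\varrho$ is affine in $t$. Being bounded, it is constant. For a unit
vector $\theta$ and $c\in\R$, consider the charge in a half-space,
$$
Q_{\theta,c}(t):=\varrho(t)\big(\{\theta\cdot x>c\}\big)\ .
$$
It takes finitely many values, and $\varphi_1*Q_{\theta,c}$ is constant. Let
$n_c(L)$ be the number of pairs $(j,t)$ with $|t|\le L$ and
$\theta\cdot q_j(t)=c$. By the area formula, $\int n_c(L)\,dc\le2NL$. By Fatou's
lemma, $\liminf n_c(L)/L<\infty$ for almost every $c$. For these $c$, Lemma
\ref{l.step} shows that $Q_{\theta,c}$ is constant almost everywhere.
Integrating in $c$, we find that $\langle\varrho(t),e^{i\xi\,\theta\cdot x}\rangle$
is independent of $t$ for all $\xi\in\R$ and all $\theta$. So $\varrho(t)$ is
constant. The group stays in the finite set $\supp\varrho(0)$, and is at rest.
\end{proof}

\subsection{Motions that are not bound}

\begin{remark}\label{hyperbola}
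Theorem \ref{t.rigid} is false for motions that are not bound, even if
$Z=\emptyset$. Let two equal charges move on the $x_1$-axis according to
$x_1=\pm v\sqrt{1+t^2}$, with $0<v<1$. Their positions on the plane
$t-\omega\cdot x=s$ are the two roots of $x_1^2=v^2\big(1+(s+\omega_1x_1)^2\big)$.
The sum of these roots is linear in $s$. So the motion is accelerated and
non-radiating.
\end{remark}

This cannot happen for generic charges.

\begin{proposition}\label{p.generic}
Suppose that $Z=\emptyset$ and that the $2^N$ sums $\sum_{j\in S}e_j$,
$S\subset\{1,\dots,N\}$, are distinct. Then in every non-radiating motion all
the particles move uniformly.
\end{proposition}

\begin{proof}
Fix $\omega$. By Theorem \ref{t.moments}, each $\mu_k$ is a polynomial, and its
degree is at most $k$ because the $w_j$ are Lipschitz. No nonempty set of
particles is neutral. Let $r$ be the largest number of distinct points among
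$w_1(s),\dots,w_N(s)$, as $s$ varies. The polynomial
$\det(\mu_{\alpha+\beta}(s))_{0\le\alpha,\beta<r}$ is nonzero exactly when there
are $r$ distinct points. On an interval free of its zeros, these points
$z_1(s),\dots,z_r(s)$ carry constant and distinct charges $c_1,\dots,c_r$. Write
$$
\sum_\alpha\frac{c_\alpha}{z-z_\alpha}=\sum_{k\ge0}\frac{\mu_k}{z^{k+1}}
=\frac{\mathsf n(z,s)}{\mathsf d(z,s)}\ ,\qquad
\mathsf d:=\prod_\alpha(z-z_\alpha)\ .
$$
The coefficients of $\mathsf d$ solve a linear system with matrix
$(\mu_{\alpha+\beta})$ and polynomial right-hand side. So they are rational in
$s$, and so are those of $\mathsf n$. The point $z_\alpha$ is the only common
root of $\mathsf d$ and $\mathsf n-c_\alpha\partial_z\mathsf d$, and it is a
simple root of $\mathsf d$. By Euclid's algorithm, $z_\alpha$ is rational in $s$.

Suppose that some $z_\alpha$ had a pole in $\C$, or grew faster than linearly at
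infinity. Let $b_1,\dots,b_r$ be the coefficients of $z_1,\dots,z_r$ at the most
singular order occurring at that point. From $\sum c_\alpha z_\alpha^k=\mu_k$ we
would get $\sum c_\alpha b_\alpha^k=0$ for all $k\ge1$, with some $b_\alpha\ne0$.
Vandermonde's determinant would then give a nonempty neutral set. Hence the
$z_\alpha$ are affine. Each $w_j$ is thus piecewise affine and $C^1$, so it is
affine, and Lemma \ref{l.three} concludes the proof.
\end{proof}

\section{Conservative dynamics}
\label{s.cons}

The electromagnetic field $F=(E,B)$ satisfies
\begin{equation}\label{maxwell}
\dot E=\curl B-\bj\ ,\quad\dot B=-\curl E\ ,\quad\diver E=\rho\ ,\quad\diver B=0\ ,
\end{equation}
with $\rho=\sum_je_j\varphi(x-q_j)$ and $\bj=\sum_je_j\dot q_j\varphi(x-q_j)$.
The particles have masses $m_j>0$ and momenta
$p_j=m_j\dot q_j(1-|\dot q_j|^2)^{-1/2}$. They obey
\begin{equation}\label{lorentz}
\begin{gathered}
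\dot p_j=e_j\,\mathcal F(t,q_j,\dot q_j)-\nabla V_j(q_j)\ ,\\
\mathcal F(t,x,u):=(\varphi*E)(t,x)+u\times\big[(\varphi*B)(t,x)+B^{\rm ex}(x)\big]\ .
\end{gathered}
\end{equation}

\begin{hyp}\label{h.ext}
The external fields are smooth, and:
\begin{itemize}
\item[(i)] each $V_j$ is bounded below, and $\nabla V_j$, $\nabla^2V_j$,
$B^{\rm ex}$, $\nabla B^{\rm ex}$ are bounded;
\item[(ii)] $\sum_{j\in S}V_j=0$ for every neutral set $S$.
\end{itemize}
\end{hyp}

\begin{remark}
Condition (ii) holds without external potentials, for electrostatic potentials
$V_j=e_jV$, and for arbitrary potentials if the charges have the same sign. It
cannot be omitted: two coinciding opposite charges of equal mass in a common
well oscillate for ever and produce no field. Potentials that tend to $+\infty$
at infinity are also covered. In that case conservation of energy bounds the
orbits, and the external fields can be cut off outside a large ball.
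\end{remark}

Let $\A(E,B):=(\curl B,-\curl E)$. This operator generates a unitary group on
$L^2$, of which \eqref{maxwell}, \eqref{lorentz} is a perturbation that is
Lipschitz on bounded sets. The energy
$$
H=\sum_j\Big(\sqrt{m_j^2+|p_j|^2}+V_j(q_j)\Big)+\frac12\|F\|_{L^2}^2
$$
is conserved. So every initial datum with $F(0)\in L^2$ that satisfies the two
constraints in \eqref{maxwell} has a unique global mild solution, as in
\cite{KS,BDD}. We call it a \emph{solution of finite energy}.

\begin{remark}\label{r.bounds}
Along such a solution $\|F\|_{L^2}$ and the $p_j$ are bounded, so that
$|\dot q_j|\le\bar v<1$. By \eqref{maxwell}, the function $\mathcal F$ is bounded
and uniformly Lipschitz in $(t,x,u)$ for $|u|\le1$. Hence the accelerations
$\ddot q_j$ are bounded and Lipschitz.
\end{remark}

The field of a unit charge moving with constant velocity $v$ is $F^v(x-vt)$,
where
\begin{gather*}
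F^v:=\big(-\nabla\Phi^v+v\,(v\cdot\nabla\Phi^v),\ -v\times\nabla\Phi^v\big)\ ,\\
\Phi^v:=\varphi*\frac1{4\pi\sqrt{(1-|v|^2)|x|^2+(v\cdot x)^2}}\ .
\end{gather*}
The \emph{stationary states} consist of particles at rest at a critical point of
$$
U(q):=\sum_jV_j(q_j)+\sum_{i<j}e_ie_j\,(\varphi*\Phi^0)(q_i-q_j)\ ,
$$
together with the field $\sum_je_jF^0(\cdot-q_j)$. The next lemma follows the
argument given in \cite{KS} for one particle.

\begin{lemma}\label{l.field}
Suppose that the distances $|q_i-q_j|$ are bounded for $t\ge0$ and that all
$\ddot q_j(t)\to0$. Then, for every $L$,
\begin{equation}\label{local}
\lim_{t\to+\infty}\Big\|F(t)-\sum_je_jF^{\dot q_j(t)}(\cdot-q_j(t))\Big\|_{L^2(|x-q_1(t)|<L)}=0\ .
\end{equation}
\end{lemma}

\begin{proof}
The difference $\tilde F$ in \eqref{local} has divergence-free components, and
$$
\tilde F(t)=e^{t\A}\tilde F(0)-\sum_je_j\int_0^te^{(t-\tau)\A}G_j(\tau)\,d\tau\ ,
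$$
where $G_j:=\big(\ddot q_j\cdot\partial_vF^v\big)\big|_{v=\dot q_j}(\cdot-q_j)$.
Approximate $\tilde F(0)$ in $L^2$ by divergence-free fields with compact
support. Since $\bar v<1$, Huygens' principle shows that the first term tends to
zero in the norm of \eqref{local}.

The components of $G_j$ are divergence-free, and
$|\nabla^lG_j(\tau,y)|\le C|\ddot q_j(\tau)|(1+|y-q_j(\tau)|)^{-2-l}$ for $l=0,1$.
If $|x-q_1(t)|<L$ and $|y-x|=t-\tau$, then
$|y-q_j(\tau)|\ge(1-\bar v)(t-\tau)-C$. By Kirchhoff's formula, the integrand is
bounded at $x$ by $C|\ddot q_j(\tau)|(1+t-\tau)^{-2}$. So the integral tends to
zero as well.
\end{proof}

\section{Dissipative dynamics}
\label{s.diss}

Although $H$ is conserved, the energy that is radiated away acts as a
dissipation. Along a solution we define $\Rad(s,\omega)$ by \eqref{rad} for
$s>s_0:=a+\max_j|q_j(0)|$; this only involves positive times. We write $\Rad_j$
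for the contribution of the $j$-th particle.

Let $g\in C_c^\infty(\R\times S^2,\R^3)$ satisfy $g\cdot\omega=0$. As in Lax and
Phillips \cite{LP}, consider the free Maxwell field
$$
E_g:=\int_{S^2}\partial_sg(t-\omega\cdot x,\omega)\,d\omega\ ,\qquad
B_g:=\int_{S^2}\omega\times\partial_sg(t-\omega\cdot x,\omega)\,d\omega\ .
$$
Taking the Fourier transform in $s$ and using polar coordinates, Plancherel's
theorem gives $\|(E_g,B_g)(t)\|_{L^2}\le C\|g\|_{L^2}$. Convolution with
$\varphi$ acts on a plane wave as convolution of its profile with $\varphi_1$.
So the change of variable $s=t-\omega\cdot q_j(t)$ and an integration by parts
give
\begin{equation}\label{pairing}
\iint\Rad_j\cdot g\;ds\,d\omega
=-e_j\int\dot q_j(t)\cdot(\varphi*E_g)(t,q_j(t))\,dt\ .
\end{equation}

\begin{lemma}\label{l.finite}
For every solution of finite energy, $\Rad\in L^2\big((s_0,\infty)\times S^2\big)$.
\end{lemma}

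\begin{proof}
Let $g$ be supported in $\{s>s_0\}$. By \eqref{maxwell}, the scalar product of
$F(t)$ with $(E_g,B_g)(t)$ has time derivative $-\int\bj\cdot E_g\,dx$, which
vanishes for large $t$. Integrating over $t\ge0$ and using \eqref{pairing}, we
obtain
$\big|\iint\Rad\cdot g\big|\le C\sup_t\|F(t)\|_{L^2}\,\|g\|_{L^2}$.
\end{proof}

We can now state the main results.

\begin{teo}\label{main}
Let Assumptions \ref{h.AP} and \ref{h.ext} hold, and consider a solution of
finite energy. Either $\sup_{t\ge0}|q_i(t)-q_j(t)|=\infty$ for some $i,j$, or
$$
\ddot q_j(t)\to0\ ,\qquad\dot q_i(t)-\dot q_j(t)\to0\qquad(t\to+\infty)
$$
for all $i,j$, and \eqref{local} holds.

If the orbits are bounded for $t\ge0$, then in addition $\dot q_j(t)\to0$, the
difference $F(t)-\sum_je_jF^0(\cdot-q_j(t))$ tends to zero in $L^2_{\rm loc}$,
and $q(t)$ approaches the set of critical points of $U$. If these are isolated,
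the solution converges to a single stationary state.
\end{teo}

\begin{teo}\label{main2}
Let Assumption \ref{h.ext} hold. Suppose that $Z=\emptyset$ and that the $2^N$
sums $\sum_{j\in S}e_j$ are distinct. Then $\ddot q_j(t)\to0$ as $t\to+\infty$,
for every $j$ and every solution of finite energy.
\end{teo}

LaSalle's principle says that the limit points of a dissipative system lie on
motions that do not dissipate. We need the following version, which requires no
compactness of the field.

\begin{lemma}[Invariance principle]\label{l.lasalle}
Consider a solution of finite energy, an index $i$ and a sequence
$t_n\to+\infty$. Put $q_j^n(t):=q_j(t_n+t)-q_i(t_n)$. Along a subsequence, for
each $j$, either $|q_j^n(0)|\to\infty$ or $q_j^n$ converges in $C^2_{\rm loc}$.
The limit curves form a non-radiating motion.
\end{lemma}

\begin{proof}
The alternative follows from Remark \ref{r.bounds} and the Arzel\`a--Ascoli
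theorem. The amplitude of the translated curves is
$$
\Rad^n(s,\omega)=\Rad\big(s+t_n-\omega\cdot q_i(t_n),\omega\big)\ ,
$$
and $t_n-|q_i(t_n)|\to\infty$. By Lemma \ref{l.finite},
$\iint\Rad^n\cdot g\to0$ for each fixed $g$. The contributions of the convergent
curves tend to those of their limits. It remains to show that a curve with
$d:=|q_j^n(0)|\to\infty$ contributes $O(1/d)$.

Use polar coordinates with axis $x$ on $S^2$, and let $\bar g(s,u)$ be the
integral of $(\varphi_1*g)(s,\cdot)$ over the azimuth at $\omega\cdot x=u|x|$.
This function is smooth on $\R\times[-1,1]$ and has compact support, uniformly in
the direction of $x$. Moreover
$$
(\varphi*E_g)(t,x)=\int_{-1}^1(\partial_s\bar g)(t-u|x|,u)\,du\ .
$$
An integration by parts in $u$ gives
$$
|(\varphi*E_g)(t,x)|\le\frac C{|x|}\,\mathbf 1_{\{||t|-|x||\le C\}}
+\frac C{|x|^2}\,\mathbf 1_{\{|t|\le|x|+C\}}\ .
$$
The world line of $q_j^n$ spends a time $O(1)$ in the first set and a time
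$O(d)$ in the second, and in both it has $|x|\ge(d-C)/2$. The claim follows from
\eqref{pairing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the mutual distances are bounded, and let $t_n\to+\infty$. By Lemma
\ref{l.lasalle}, a subsequence of the translates converges to a bound
non-radiating motion $q^*$ of all $N$ particles. Take an open interval of
regular times for $q^*$. By Theorem \ref{t.rigid}, the charged groups have zero
acceleration there.

Let $S$ be a neutral group. Sum \eqref{lorentz} over $S$. By Assumption
\ref{h.ext} and Remark \ref{r.bounds}, the original solution satisfies
$$
\Big|\sum_{j\in S}\dot p_j\Big|
\le C\sum_{i,j\in S}\big(|q_i-q_j|+|\dot q_i-\dot q_j|\big)\ .
$$
In the limit the right-hand side vanishes on our interval. So the total momentum
of the group is constant, and hence so is the common velocity of its members.

The regular times are dense, so $\ddot q_j^*\equiv0$ for all $j$. Since $q^*$ is
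bound, its constant velocities are all equal. If the orbits are bounded, they
are zero. As the sequence $t_n$ was arbitrary, this proves the statements on
accelerations and velocities, and Lemma \ref{l.field} gives \eqref{local}.

If the orbits are bounded, then $F^{\dot q_j(t)}\to F^0$ in $L^2$, which gives the
statement on the field. Equation \eqref{lorentz} then becomes
$\dot p_j=-\nabla_{q_j}U(q)+o(1)$. Since $\dot p_j\to0$, every limit point of
$q(t)$ is critical for $U$. The set of limit points is connected, which proves
the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $i$ and $t_n\to+\infty$. The limit motion of Lemma \ref{l.lasalle} contains
the $i$-th particle, and its charges satisfy the hypothesis of Proposition
\ref{p.generic}. Hence $\ddot q_i(t_n)\to0$ along a subsequence. Since the
sequence was arbitrary, $\ddot q_i(t)\to0$.
\end{proof}

\begin{remark}
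Assumption \ref{h.AP} cannot be removed from Theorem \ref{main}. Following Schott
\cite{schott}, take $N=1$ and $Z=\Omega\Z\setminus\{0\}$ (Remark
\ref{r.examples}). Let the charge move on a circle of radius $r<1/\Omega$ around
the origin with angular velocity $\Omega$, and let $F$ be its retarded field.
The integrals of $\rho$ and $\bj$ over the planes $t-\omega\cdot x=s$ are
convolutions of $\varphi_1$ with functions of period $2\pi/\Omega$, so they do
not depend on $s$. Hence Lemma \ref{l.exterior} applies to the sources
$\curl\bj$ and $-\nabla\rho-\partial_t\bj$ of $B$ and $E$. Outside a ball $F$ is
therefore static and equal to its time average, which is $O(|x|^{-2})$. So its
energy is finite.

The field rotates rigidly, so its energy is constant and it does no work on the
charge. By reflection symmetry the self-force is then radial, of constant size.
A suitable radial potential $V_1$ with compact support makes the circular motion
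a solution. This solution is bounded and never relaxes.
\end{remark}

\appendix
\section{The field outside a non-radiating source}

The following lemma is a variant of Friedlander's uniqueness theorem for
radiation fields \cite{friedlander}.

\begin{lemma}\label{l.exterior}
Let $|v|<1$. Let $\sigma$ be smooth on $\R^4$, bounded with all its derivatives,
and supported in $\{|x-vt|\le L\}$. Suppose that
$\int\sigma(s+\omega\cdot y,y)\,dy=0$ for all $s$ and $\omega$. Then the retarded
solution of $(\partial_t^2-\Delta)u=\sigma$ satisfies
$(\partial_t+v\cdot\nabla)u=0$ for $|x-vt|>L_0$, where $L_0$ depends only on $L$
and $v$.
\end{lemma}

\begin{proof}
The hypothesis and the retarded fundamental solution are Lorentz invariant, so
we may assume $v=0$. We have
$$
u(t,x)=\int\frac{\sigma(t-|x-y|,y)}{4\pi|x-y|}\,dy\ .
$$
Let $Y$ be a spherical harmonic of degree $l$, let $P_l$ be the Legendre
polynomial, and put $u_Y(t,r):=\int_{S^2}u(t,r\omega)Y(\omega)\,d\omega$. For
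$r>L$, the Funk--Hecke formula and the substitution $|r\omega-y|=r-z$ give
$$
u_Y=\frac1r\int\frac{Y(y/|y|)}{2|y|}\int_{-|y|}^{|y|}\sigma(t-r+z,y)\,
P_l\Big(\frac z{|y|}+\frac{|y|^2-z^2}{2r|y|}\Big)\,dz\,dy\ .
$$
Thus $u_Y=\sum_{k=1}^{l+1}a_k(t-r)\,r^{-k}$, with $a_k$ smooth and bounded. Using
the Funk--Hecke formula again,
$$
a_1(s)=\frac1{4\pi}\int_{S^2}Y(\omega)\int\sigma(s+\omega\cdot y,y)\,dy\,d\omega=0\ .
$$
For $r>L$ the wave equation reads
$$
2k\,a_{k+1}'=\big(l(l+1)-k(k-1)\big)\,a_k\ .
$$
By induction each $a_k$ is a polynomial. Being bounded, it is constant. Hence
$\partial_tu_Y=0$ for every $Y$, and $\partial_tu=0$ for $|x|>L$.
\end{proof}

\end{document}
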